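\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainlemma}{Main Lemma}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\gap}{\mathsf{gap}}
\newcommand{\Lst}{\mathsf{List}}
\newcommand{\Lowest}{\mathsf{Lowest}}
\newcommand{\Rse}{\mathsf{Raise}}
\newcommand{\Del}{\mathsf{Delete}}
\newcommand{\PP}{\mathcal{P}}

\title{Linear-Time Algorithms for Small-Capacity Maximum Flow\\
and Edge Connectivity in Dense Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a maximum flow in an $n$-vertex directed graph can be found in
$O(n^2)$ expected time when the capacities are integers of size at most
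$2^{(\log n)^\gamma}$, for an absolute constant $\gamma>0$.
The bound hides no logarithmic factors and does not depend on the value of the
flow, so it is linear on dense graphs.
As an application, we compute the edge connectivity of a directed graph in
$O(n^2)$ time. Thus, on dense directed graphs, both pairwise and global
$k$-edge-connectivity can be tested in linear time even when $k$ is unbounded.

Both results follow from a stronger statement: the $O(n^2)$ cost is paid only
once per graph, and apart from it, each maximum flow takes
$n^2/2^{\Omega((\log n)^\gamma)}$ time.

The proof builds on the online matrix-vector multiplication algorithm of Larsen
and Williams and on the weighted push-relabel framework of Bernstein, Blikstad,
Li, Saranurak, and Tu.
\end{abstract}

\section{Introduction}
In their 1974 textbook, Aho, Hopcroft, and Ullman~\cite[Problem~5.30]{AHU} posed
the problem of finding the $k$-connected components of a graph in linear time.
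Korhonen~\cite{Kor} solved several versions of it for undirected graphs and
constant $k$, with running time $k^{O(k^2)}n+O(m)$. He also noted that the
problem can be read as asking for a bound that does not depend on $k$.

Under this second reading, even the test of whether two given vertices are
$k$-edge-connected is a maximum flow problem. Maximum flow can now be solved in
near-linear time, but the published algorithms lose at least polylogarithmic
factors. We remove these factors for dense graphs, and our algorithm works for
directed graphs as well.

\paragraph{Computing a maximum flow.}
For unit capacities, the classical bound is $O(n^{2/3}m)$~\cite{ET}, which is
$O(n^{8/3})$ on dense graphs. Goldberg and Rao~\cite{GR} extended it to general
integer capacities at the cost of logarithmic factors. Van den Brand, Lee, Liu,
Saranurak, Sidford, Song, and Wang~\cite{BLL} reached $\tO(m+n^{3/2})$ with an
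interior point method, where $\tO$ hides factors polynomial in $\log n$.
This was followed by the $m^{1+o(1)}$ bound of Chen, Kyng, Liu, Peng, Probst
Gutenberg, and Sachdeva~\cite{CKL} and, very recently, by the $\tO(m)$ bound of
Wice~\cite{Wice}. Among augmenting path algorithms, Bernstein, Blikstad,
Saranurak, and Tu~\cite{BBST} obtained $n^{2+o(1)}$, and together with
Li~\cite{BBLST} they improved it to $\tO(n^2)$.
For dense directed graphs, the best of these bounds is $n^2\log^{O(1)}n$, even
with unit capacities.

Throughout the paper, $\gamma>0$ is an absolute constant fixed in
Section~\ref{sec:prelim}, and
\[U=2^{\lceil(\log n)^\gamma\rceil}.\]
Note that $U$ grows faster than every fixed power of $\log n$.

\begin{theorem}\label{thm:flow}
There is a Las Vegas algorithm that, given an $n$-vertex directed graph with
integer capacities at most $U$ and two vertices $s$ and $t$, in expected time
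$O(n^2)$ returns a maximum $(s,t)$-flow and a minimum $(s,t)$-cut.
\end{theorem}

The bound is optimal as a function of $n$, because $\Omega(n^2)$ entries of the
adjacency matrix must be read just to decide whether $t$ is reachable from $s$.
By the usual reductions, the theorem also covers vertex-disjoint paths and
bipartite matching.

\paragraph{Many flows in one graph.}
The quadratic part of the running time is spent on reading the matrix. This work
can be shared between computations, which gives our main theorem.

\begin{theorem}\label{thm:many}
There is a randomized algorithm that, given an $n$-vertex directed graph with
integer capacities at most $U$ and an online sequence of $q\le n^2$ vertex pairs,
in expected total time $O(n^2+qn^2/\sqrt U)$ returns a maximum flow and a minimum
cut for each pair. The answers are correct with high probability.
\end{theorem}

Each flow is returned as a list of its $n^{3/2+o(1)}$ non-zero entries.

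\paragraph{Edge connectivity.}
The \emph{edge connectivity} of a directed graph is the least number of arcs
leaving a non-empty proper subset of its vertices. Gabow~\cite{Gab} showed how to
test whether it is at least $k$ in time $O(km\log(n^2/m))$. For unbounded $k$,
Fleischmann, Li, Saranurak, and Wang~\cite{FLSW} recently reduced the problem to
maximum flow instances of total size $\tO(m)$, which with~\cite{Wice} gives
$\tO(m)$ time. We use their algorithm for unbalanced cuts and
Theorem~\ref{thm:many} for balanced cuts.

\begin{corollary}\label{cor:conn}
There is a randomized algorithm that, given an $n$-vertex simple directed graph,
in expected time $O(n^2)$ returns its edge connectivity and a minimum cut, with
high probability.
\end{corollary}

These results do not settle the unbounded-$k$ reading of the problem
of~\cite{AHU} in full. Our running time is linear only when $m=\Omega(n^2)$, and
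we treat neither global vertex connectivity nor the computation of all
components at once. We also do not obtain $O(n^2)$ for polynomially large
capacities.

\paragraph{Our techniques.}
We start from the data structure of Larsen and Williams~\cite{LW}, which
remembers sparse submatrices that it has already scanned. It finds the unscanned
entries of a new submatrix with the polynomial method~\cite{Raz,AWY}. Their
scanning takes $n^2\,2^{O(\sqrt{\log n})}$ time in total. We reduce this to
$O(n^2)$ by listing unscanned entries in constant time each. We then extend the
structure so that it answers queries about one row at a time while entries are
being deleted.

On the flow side, we take from~\cite{BBST} the directed expander hierarchy and the
arc lengths derived from it, and from~\cite{BBLST} the idea of attaching a star
to each expander. Such lengths were used earlier for decremental shortest
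paths~\cite{BGW}. Paths are chosen by multiplicative weights~\cite{GK}, and the
hierarchy is built by the cut-matching game~\cite{KRV,Lou} with fake
edges, as in~\cite{CGL}. What we add is a version of this framework that, on top of
the data structure, does only $n^2/U^{\Omega(1)}$ work. In particular, it cannot
afford a single pass over the arcs.

\paragraph{Organization of the paper.}
Section~\ref{sec:overview} explains the algorithm informally, and
Section~\ref{sec:prelim} fixes notation and states the results we cite.
Section~\ref{sec:roadmap} states three main lemmas and derives the theorems and
the corollary from them. The main lemmas are proved in
Sections~\ref{sec:search}, \ref{sec:route}, and~\ref{sec:level}.

\section{Overview}\label{sec:overview}

\paragraph{Finding a sparse subgraph.}
A graph with $\tO(n^2/U^2)$ arcs can be handed to a known flow algorithm. So it is
enough to find, in the current residual graph, a subgraph of this size that
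carries a good fraction of the remaining flow. We augment in the subgraph and
repeat. The flows we add have small supports, so all residual graphs have almost
the same adjacency matrix as the input.

\paragraph{Scanning arcs lazily.}
Suppose first that the residual graph is acyclic, and give each arc a length
equal to the distance between its ends in a topological order. Every path then
has length at most $n$. If we search for paths with approximate distance labels,
an arc of length $N$ needs to be examined only about $n/N$ times. These arcs lie
in $O(n/N)$ blocks of size $N\times N$ along the diagonal of the matrix, so each
length scale costs about $n^2$.

Each block is scanned many times, and the Larsen--Williams structure makes
repeated scans cheaper. This fails at the two ends of the range of scales.
Large blocks are too expensive to read even once for each new vertex order. We
serve them from a single structure for the input matrix, whose reading cost must
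therefore be $O(n^2)$. Tiny blocks allow no speedup at all. We remove them by
rounding all lengths up to a threshold $z=n^{o(1)}$. Rounding loses only $O(z^2)$
augmenting paths, which we later find one at a time.

\paragraph{Cycles.}
In a general graph, some arcs point backwards in any order. A hierarchy assigns
each such arc to a cluster, in which the tails of the assigned arcs are well
connected to each other. We represent these connections by an artificial hub
vertex. The hierarchy is built one level at a time, and the flows that build a
level use the hubs of the earlier levels.

\paragraph{Arc capacities.}
Capacities on arcs cause two further problems. First, the paths can use up a
dense set of arcs inside a block, so the data structure has to support deletions.
Second, the flows needed for the first levels of the hierarchy have value close
to $n^2$, which is too much to route path by path. For those levels we use a
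random sample of the arcs. Sampling loses $\tO(nU^2)$ arcs additively, and this
loss is negligible until the flows have become small enough for the path
algorithm.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Model of computation.}
We use the word RAM with $\Theta(\log n)$-bit words and random words. Logarithms
are in base two, $n$ is assumed to be large, and $\tO$ always refers to powers of
$\log n$. Time bounds are in expectation. An event holds \emph{with high
probability} if it fails with probability $n^{-c}$, for a constant $c$ that we
may choose. Our subroutines use fresh randomness and succeed with high
probability, and we analyze executions in which none of them fails. The other
executions are stopped after polynomially many steps.

Given a membership test for a set $Y\subseteq[N]$, a Chernoff bound shows that
$O(T\log n)$ random samples estimate $|Y|$ to within $(|Y|+N/T)/10$. We use this
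without further comment.

\paragraph{Digraphs and demands.}
A \emph{digraph} has no loops or parallel arcs, but may have antiparallel arcs.
We identify it with its Boolean adjacency matrix. The input has vertex set $V$,
and $A$ denotes the matrix of its arcs of positive capacity. For a function $\mu$
on vertices we write $\mu(W)=\sum_{u\in W}\mu(u)$.

A \emph{demand} assigns a non-negative amount to each ordered pair of vertices.
It is \emph{routable in $H$ with congestion $\kappa$} if these amounts can be sent
simultaneously and fractionally along directed paths of $H$, with at most
$\kappa$ in total on each arc. An arc $(u,v)$ is \emph{backward} in an ordered
partition if the part of $u$ comes after the part of $v$. A linear order is an
ordered partition into singletons.

\paragraph{Parameters.}
Let $c_0\ge2$ be the integer constant of Lemma~\ref{lem:uncovered}, whose proof
does not involve the parameters below. We set
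\[\gamma=\frac1{2c_0^2},\qquad Q_1=U^{20},\qquad z=2^{(\log Q_1)^{c_0}},
\qquad Q_2=z^3.\]
Every fixed power of $\log n$ is $U^{o(1)}$, and we have $U=z^{o(1)}$ and
$z=n^{o(1)}$. Call a pair $(N,Q)$ \emph{valid} if $Q\ge\log n$ and
$2^{(\log Q)^{c_0}}\le N\le n$. Then $(N,Q_1)$ is valid whenever $z\le N\le n$.
The pair $(n,Q_2)$ is valid because $(\log Q_2)^{c_0}=O(\sqrt{\log n})$.

\paragraph{Results that we cite.}
\begin{lemma}[\cite{BLL}]\label{lem:mcf}
A minimum-cost maximum flow in a graph with $N$ vertices, $m$ arcs, and integer
capacities and costs, all bounded by $n^{O(1)}$, can be computed in time
$\tO(m+N^{3/2})$.
\end{lemma}

The flow is integral. With dynamic trees~\cite{ST}, we can also list in $\tO(m)$
time the ends and the amounts of the at most $m$ paths in a decomposition of it.

\begin{lemma}[\cite{Cop}; see also~\cite{Wil}]\label{lem:cop}
Over a field whose size is at least a sufficiently large polynomial in $M$, an
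$M\times M^{1/6}$ matrix and an $M^{1/6}\times M$ matrix can be multiplied with
$M^2\log^{O(1)}M$ field and word operations.
\end{lemma}

We fix a field $\mathbb F$ of characteristic two with $n^{\Theta(1)}$ elements,
where the exponent is large. Its operations take constant time, using tables of
size $o(n)$ for multiplying and reducing short pieces of polynomials.
The next result is needed only for Corollary~\ref{cor:conn}.

\begin{lemma}[\cite{FLSW} with~\cite{Wice}]\label{lem:flsw}
A global minimum cut of a directed graph with $n$ vertices, $m$ arcs, and
polynomially bounded integer weights can be computed in time $\tO(m+n)$ with high
probability.
\end{lemma}

\section{Roadmap}\label{sec:roadmap}
We now state the three main lemmas and deduce our results from them.

\subsection{Searching in a matrix}
Let $B$ be an $N\times N$ Boolean matrix whose entries can be read in $\tO(1)$
time. A \emph{search structure of height $S$} for $B$ keeps for every column a
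\emph{level} in $\{0,\dots,S-1,\infty\}$, with given initial values. It supports
three operations.
\begin{itemize}
\item $\Del(u,v)$ sets $B[u,v]$ to zero.
\item $\Rse(v)$ increases the finite level of column $v$ by one, where $S-1$ is
followed by $\infty$.
\item $\Lowest(u)$ returns a column $v$ of least finite level among those with
$B[u,v]=1$, or reports that there is none.
\end{itemize}

\begin{mainlemma}\label{ml:search}
For every valid pair $(N,Q)$, there is a search structure of height $S$ that
processes $x$ operations in time $\tO(SN^2/Q+xQ^4)$, plus a \emph{reading cost}
of $\tO(N^2)$.

Moreover, fix $Q$ and let $N=n$. Call a structure \emph{shared} if its matrix
always differs from $A$ in at most $n^{1.7}$ entries, which are given in a list.
The reading costs of all shared structures are $O(n^2)$ in total.
\end{mainlemma}

Shared structures are used only with $Q_1$ and $Q_2$. Their reading cost is thus
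$O(n^2)$ over the whole algorithm, and we leave it out of the time bounds of the
other lemmas.

\subsection{Hierarchies}
From now on, $D$ is a digraph on $V$ that differs from $A$ in at most $n^{1.6}$
listed entries.

Let $\PP_0,\dots,\PP_{h-1}$ be ordered partitions of $V$. For $0\le i\le h$, an
\emph{$i$-cluster} is a maximal set of vertices that is split by none of
$\PP_i,\dots,\PP_{h-1}$. The only $h$-cluster is $V$. The \emph{induced order}
sorts the vertices by $\PP_{h-1}$, breaks ties by $\PP_{h-2}$, and so on, and
finally breaks ties by vertex index. Every cluster is an interval of this order.

A \emph{hierarchy of height $h$} for $D$ consists of such partitions, functions
$\mu_0,\dots,\mu_h\colon V\to\{0,\dots,n^2\}$, and a subgraph $H\subseteq D$,
satisfying two conditions.
\begin{enumerate}
\item[(H1)] Each arc of $D$ that is backward in the induced order can be assigned
an index $i\le h$ so that its ends lie in one $i$-cluster, and so that for all
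$u$ and $i$, at most $\mu_i(u)$ arcs with tail $u$ get the index $i$.
\item[(H2)] Let $i<h$. Consider any demand whose pairs lie inside parts of
$\PP_i$, and in which every vertex $u$ sends at most $\mu_i(u)$ and receives at
most $\mu_i(u)$. This demand is routable in $H$ with congestion $U^4$.
\end{enumerate}
The assignment and the routings only have to exist; we never compute them.
We call $\nu=\mu_h$ the \emph{pending weight}, since (H2) says nothing about it.
Taking $\mu_0(u)=n$ for all $u$ and $H=\emptyset$ gives a hierarchy of height zero.

\begin{mainlemma}\label{ml:route}
There is an algorithm that, given
\begin{itemize}
\item a hierarchy for $D$ of height $O(\log n)$, a set $W\subseteq V$, and
\item non-negative integer source amounts and sink amounts on $W$, with disjoint
supports and each of total at most $nU^6$,
\end{itemize}
in time $\tO(n^2/U^4)$ returns a multiset of $P$ source-sink pairs, a set $F$ of
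arcs of $D[W]$, and a set $Z\subseteq W$, so that the following hold.
\begin{enumerate}
\item No vertex is in more pairs than its amount. The set $Z$ contains every
source whose amount is not used up, and no sink whose amount is not used up.
\item $D$ has $O((P+\nu(W))/U^5+z^2)$ arcs from $Z$ to $W\setminus Z$.
\item Take any calls with the same hierarchy and pairwise disjoint sets $W$. The
demand with one unit for each of their pairs is routable with congestion
$O(U^5\log n)$ in the union of $H$ and their sets $F$.
\end{enumerate}
\end{mainlemma}

\begin{mainlemma}\label{ml:level}
There is an algorithm that, given a hierarchy for $D$ of height $h=O(\log n)$ with
$\nu(V)>U^3z^2$, in time $\tO(n^2/U^2)$ returns a hierarchy of height $h+1$ whose
total pending weight is at most $\nu(V)/2$. It adds $\tO(n^2/U^2)$ arcs to $H$.
\end{mainlemma}

\subsection{Putting things together}
For a digraph $H$, let $\lambda(H)$ be the maximum number of arc-disjoint
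$(s,t)$-paths in it.

\begin{lemma}\label{lem:phase}
There are a constant $C$ and an algorithm that in time $\tO(n^2/U^2)$ finds
arc-disjoint $(s,t)$-paths in $D$ with $O(n^{3/2})$ arcs in total. If
$\lambda(D)\ge Cz^2$, it finds $\Omega(\lambda(D)/\log n)$ paths.
\end{lemma}
\begin{proof}
Starting from height zero, $O(\log n)$ applications of Main Lemma~\ref{ml:level}
give a hierarchy with $\nu(V)\le U^3z^2$. We apply Main Lemma~\ref{ml:route} with
$W=V$, the source $s$, and the sink $t$, both with amount $nU^6$. By its third
item, $\lambda(H\cup F)=\Omega(P/(U^5\log n))$. Since $\lambda(H\cup F)<n$, the
amounts are not used up, so $Z$ contains $s$ and not $t$. The second item now
gives $\lambda(D)=O(P/U^5+z^2)$. For a large enough $C$, the assumption
$\lambda(D)\ge Cz^2$ therefore implies $\lambda(H\cup F)=\Omega(\lambda(D)/\log n)$.

The graph $H\cup F$ has $\tO(n^2/U^2)$ arcs. We apply Lemma~\ref{lem:mcf} to it
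with unit capacities and unit costs. The resulting flow is acyclic, and we bound
its support as in~\cite{KL}. In a topological order of the support, at most
$n^{3/2}$ arcs advance by at most $\sqrt n$ positions. Each of the fewer than $n$
paths has at most $\sqrt n$ other arcs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
For a given pair $(s,t)$ we start with the zero flow, and store the changes to
it in a search tree. In one \emph{phase}, we let $D$ consist of the ordered pairs
with positive residual capacity, and send one unit along each path given by
Lemma~\ref{lem:phase}.

Let $f$ be the maximum value of a flow in the residual network. Residual
capacities are at most $2U$, so $f\le2U\lambda(D)$. While $f\ge2CUz^2$, a phase
thus decreases $f$ by an $\Omega(1/(U\log n))$ fraction. After $O(U\log^2n)$
phases, which take $\tO(n^2/U)$ time, we have $f=O(Uz^2)$.

We finish with single augmenting paths. Each is found by a graph search that uses
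a shared structure of height one with parameter $Q_2$. A vertex is raised to
level $\infty$ when it is reached, so $\Lowest(u)$ returns an unreached
out-neighbor of $u$. One search makes $O(n)$ operations and takes $\tO(n^2/z^3)$
time, so all searches take $\tO(Un^2/z)$ time. The last search does not reach
$t$, and the vertices that it reaches form a minimum cut.

In total, the flow changes on $\tO(Un^{3/2}+Uz^2n)$ pairs. Hence all digraphs $D$
that arise differ from $A$ in at most $n^{1.6}$ entries, as required. One pair
$(s,t)$ takes $\tO(n^2/U)=O(n^2/\sqrt U)$ time, and the shared reading cost is
$O(n^2)$ over all pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
We run the algorithm of Theorem~\ref{thm:many} with $q=1$ for $O(n^2)$ steps. It
finishes correctly with probability at least $1/2$. We check in $O(n^2)$ time that
the flow is feasible and that its value equals the capacity of the cut, and
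restart if the run did not finish or the check fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conn}]
Let $K=\lceil U^{1/5}\rceil$, and let $X$ be the side of a minimum cut that the
cut arcs leave. We return the best cut found in the following cases.

Suppose that both sides have at least $n/K$ vertices. Among $O(K^2\log n)$ random
pairs, one has $s\in X$ and $t\notin X$. Theorem~\ref{thm:many} handles all of
these pairs in $O(n^2)$ time.

Otherwise we may assume $|X|<n/K$, by also running the algorithm on the reversed
graph. Let $\delta$ be the minimum out-degree. If $\delta\ge2n/K$, then either
$|X|=1$, or at least $|X|(\delta-|X|)\ge\delta$ arcs leave $X$. In both cases a
single vertex gives a minimum cut.

If $\delta<2n/K$, every vertex of $X$ has out-degree at most $\delta+|X|<3n/K$. We
contract all vertices of out-degree at least $3n/K$, if there are any, into one
vertex, and replace its outgoing arcs by arcs of weight $n^2$ to all other
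vertices. This keeps the cut at $X$ and creates no smaller cut. The new graph has
$O(n^2/K)$ arcs, so Lemma~\ref{lem:flsw} takes $o(n^2)$ time on it.
\end{proof}

\section{Searching in a matrix}\label{sec:search}
In this section we prove Main Lemma~\ref{ml:search}. A \emph{rectangle} is a set
of cells of the form $X\times Y\subseteq[N]\times[N]$.

\subsection{Listing uncovered cells}
In the next lemma it is essential that $|E|$ is multiplied only by a constant.

\begin{lemma}\label{lem:uncovered}
There is an integer $c_0\ge2$ for which the following holds whenever $(N,Q)$ is
valid. Given $d\le Q^6$ rectangles $X_i\times Y_i$ and a rectangle $X\times Y$, we
can list a superset of
\[E=(X\times Y)\setminus\bigcup_{i=1}^d(X_i\times Y_i)\]
in time $O(|E|+N^2/Q^6)$.
\end{lemma}
\begin{proof}
Call a cost \emph{minor} if it is at most $N\cdot2^{(\log Q)^{O(1)}}$. The
exponents that appear below do not depend on $c_0$. We choose $c_0$ so large that
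all minor costs are $O(N^2/Q^6)$.

Let $p=\lceil8\log Q\rceil$, and choose independent uniformly random sets
$I_1,\dots,I_p\subseteq[d]$. Following~\cite{Raz,AWY}, define a matrix over the
two-element field by
\[G[u,v]=[u\in X]\,[v\in Y]\prod_{k=1}^p
\Bigl(1+\sum_{i\in I_k}[u\in X_i]\,[v\in Y_i]\Bigr).\]
The cells of $E$ have the value one, and any other cell has the value one with
probability at most $2^{-p}$. So the expected number of ones is at most
$|E|+N^2/Q^8$, and we will list all of them. A single entry can be evaluated in
$Q^{O(1)}$ time. Expanding the product writes $G=G_1G_2$ with inner dimension
$\Delta=(d+2)^p=2^{O(\log^2Q)}$, padding with zeros if needed. Computing the two
factors has minor cost. Let $M=\Delta^6$.

For each row $u$, we find by sampling a power of two $\rho_u\in[Q^{-8},1]$ that is
at least the fraction of ones in the row, and at most a constant times the sum of
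this fraction and $Q^{-8}$. This has minor cost. There are $O(\log Q)$ different
values $\rho_u$. It therefore suffices to handle a set $R$ of rows with a common
value $\rho$ in time $O(\rho N|R|)$, plus a minor cost.

Choose an integer $\theta=(\log Q)^{O(1)}$ that is at least $\log^2Q$ and at least
the factor $\log^{O(1)}M$ of Lemma~\ref{lem:cop}. Permute the columns randomly and
divide them into \emph{buckets} of $b=\lceil\theta/\rho\rceil$ columns, padding
the last bucket with zero columns. Choose $\xi_1,\dots,\xi_b\in\mathbb F$
uniformly at random. The \emph{fingerprint} of a set $J\subseteq[b]$ is
$\sum_{j\in J}\xi_j$.

For every row of $R$ and every bucket, we compute the fingerprint of the set of
positions of its ones. Since $\mathbb F$ has characteristic two, this is a linear
function of the row. The fingerprints are thus the entries of a product of an
$|R|\times\Delta$ matrix and a $\Delta\times\lceil N/b\rceil$ matrix over
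$\mathbb F$, and forming these matrices has minor cost. We split the product into
$M\times M$ blocks and apply Lemma~\ref{lem:cop}. This takes time
\[O\bigl((|R|+M)(N/b+M)\theta\bigr),\]
which is $O(\rho N|R|)$ plus a minor cost.

Next, we put all subsets of $[b]$ of size at most $12\theta$ into a hash table,
keyed by their fingerprints. There are at most $(b+1)^{12\theta}$ of them, so this
has minor cost. For each row and bucket we look up the fingerprint. If it is
found, we output the stored set. Two different sets have equal fingerprints with
probability $1/|\mathbb F|$, so all these outputs are correct with high
probability. If it is not found, we evaluate the $b$ entries directly.

The number of ones of a row in a bucket is hypergeometric with mean at most
$2\theta$. It exceeds $12\theta$ with probability at most $2^{-12\theta}$, while
direct evaluation costs $Q^{O(1)}$. Each row and bucket therefore takes
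$O(\theta)$ expected time, for a total of $O(\rho N|R|)$.
\end{proof}

\subsection{Rectangle queries}
The following structure is a variant of that in~\cite{LW}.

\begin{lemma}\label{lem:list}
Let $(N,Q)$ be valid, and let $B$ be an $N\times N$ Boolean matrix subject to
deletions. There is a data structure with an operation $\Lst(X,Y)$ that returns
all ones of $B$ in $X\times Y$. A call that returns $y$ cells takes
\[O\Bigl(N^2/Q^6+Qy+\sum_{u\in X}k_u\Bigr)\]
steps, where the numbers $k_u\ge0$ are the same for all calls and
$\sum_uk_u\le N^2/Q$. In addition, all calls together take $O(N^2)$ steps. A step
is a word operation or an access to an entry of $B$.
\end{lemma}
\begin{proof}
We store a collection of rectangles and a bit matrix marking the cells that they
cover. For each row $u$ we store a list of the covered cells in that row that were
ones when they became covered. Let $k_u$ be the final length of this list.

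To answer a query, we first scan the lists of the rows in $X$, and report the
cells that lie in $X\times Y$ and are still ones. We then find the set $E$ of
uncovered cells of $X\times Y$, by filtering the output of
Lemma~\ref{lem:uncovered} with the bit matrix. We read these cells and report the
ones among them.

If $|E|\ge N^2/Q^6$ and $E$ contains at most $|E|/Q$ ones, we store the rectangle
$X\times Y$ and update the bit matrix and the lists. The sets $E$ of such queries
are disjoint. Hence at most $Q^6$ rectangles are stored, the lists have total
length at most $N^2/Q$, and the terms $O(|E|)$ of these queries sum to $O(N^2)$.
For every other query, $|E|\le N^2/Q^6+Qy$.
\end{proof}

The additional $O(N^2)$ steps are what we called the reading cost. All shared
structures with parameter $Q$ use a single copy of Lemma~\ref{lem:list} for the
fixed matrix $A$, whose entries can be read in constant time. They obtain
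$\Lst(X,Y)$ for their own matrix by calling it for $A$ and correcting the at most
$n^{1.7}$ differences. This adds $\tO(Qn^{1.7})=O(n^2/Q^6)$ time to a call, so the
bound of the lemma continues to hold.

\subsection{The search structure}
\begin{proof}[Proof of Main Lemma~\ref{ml:search}]
Let $T=Q^2$. We divide the operations into \emph{epochs}, each containing
$\lfloor N/T\rfloor$ raises. There are $O(TS)$ epochs. A level is \emph{crowded} in
an epoch if at least $N/T$ columns have exactly that level when the epoch begins.
At most $T$ levels are crowded, and any other level has at most $2N/T$ columns
throughout the epoch. We keep the columns of each level in a linked list.

Let $Y_\ell$ be the set of columns of level at most $\ell$, and let
\[\Gamma(u,\ell)=\{v\in Y_\ell : B[u,v]=1\}.\]
These sets only shrink. A pair $(u,\ell)$ may at some moment receive a
\emph{candidate list}, which is then equal to $\Gamma(u,\ell)$ and afterwards
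remains a superset of it. This happens at most once for each pair. Each row $u$
also has a pointer $\ell(u)$, initially zero, such that $\Gamma(u,\ell)$ is empty
for all $\ell<\ell(u)$.

To answer $\Lowest(u)$, we repeat the following steps with $\ell=\ell(u)$, and
report that there is no column if $\ell$ reaches $S$.
\begin{enumerate}
\item If $(u,\ell)$ has no list and $\ell$ is not crowded, create the list by
scanning the columns of level exactly $\ell$.
\item If $(u,\ell)$ has no list and $\ell$ is crowded, do the following.
\begin{enumerate}
\item Sample $\Theta(T\log n)$ columns, and return one that is in $\Gamma(u,\ell)$
if possible. If this fails, then $|\Gamma(u,\ell)|<N/T$.
\item If $\ell$ has not been \emph{refreshed} in this epoch, refresh it now. That
is, among the rows $u'$ with no list for $\ell$, select by sampling a set $X$ that
includes all with $|\Gamma(u',\ell)|\le3N/T$ and none with
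$|\Gamma(u',\ell)|>6N/T$. Create their lists with one call to $\Lst(X,Y_\ell)$.
\item If $(u,\ell)$ still has no list, create it by scanning the whole row.
\end{enumerate}
\item Discard entries from the front of the list until the first entry belongs to
$\Gamma(u,\ell)$, and return that entry. If the list runs out, increase $\ell(u)$.
\end{enumerate}
The answer is correct by the invariant on $\ell(u)$.

There are at most $x+NS$ iterations, so step~2(a) takes
$\tO((x+NS)T)=\tO(xQ^2+SN^2/Q)$ time in total. Step~1 takes $O(NS\cdot N/T)$
steps. Discarding an entry is paid for by its creation.

There are $O(T^2S)$ refreshes. Their sampling and the first term of
Lemma~\ref{lem:list} cost $\tO(T^2S(NT+N^2/Q^6))=\tO(SN^2/Q)$. Each pair
$(u,\ell)$ takes part in at most one call to $\Lst$, where it contributes at most
$6N/T$ cells to the output. The other two terms of Lemma~\ref{lem:list} therefore
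sum to $O(Q\cdot NS\cdot N/T+S\sum_uk_u)=O(SN^2/Q)$.

Finally, suppose that step~2(c) scans a row $u$. When $\ell$ was refreshed in this
epoch we had $|\Gamma(u,\ell)|>3N/T$, and now $|\Gamma(u,\ell)|<N/T$. Raises
explain at most $N/T$ of this decrease, so at least $N/T$ entries of row $u$ were
deleted in this epoch. In one epoch, the row is scanned at most once for each
crowded level, for a total of $TN$ steps. This is at most $T^2=Q^4$ steps per
deletion.
\end{proof}

We will also need to count backward arcs without listing all of them.

\begin{lemma}\label{lem:count}
Given an ordered partition of a set $W\subseteq V$, we can in time $\tO(n^2/U^4)$
compute integers $b(u)$ with $b^*(u)\le b(u)\le2b^*(u)$, where $b^*(u)$ is the
number of backward arcs of $D[W]$ with tail $u$.
\end{lemma}
\begin{proof}
Divide the parts into $O(U^4)$ consecutive groups, each of which is a single part
or has at most $n/U^4$ vertices. Backward arcs inside groups are counted directly.
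For each group, let $Y$ be the union of the earlier groups. With $T=Q_1^2$,
sampling gives for each vertex of the group either a sufficiently accurate
estimate of its number of arcs to $Y$, or the guarantee that this number is
$O(n/T)$. For the latter vertices we make one shared call to $\Lst$ with parameter
$Q_1$. Every row occurs in at most one call, so the calls take
$\tO(U^4n^2/Q_1^6+n^2/Q_1)$ time.
\end{proof}

\section{Routing with hubs}\label{sec:route}
In this section we prove Main Lemma~\ref{ml:route}. We restrict the clusters and
the induced order to $W$, and let $\tau(u)\in[|W|]$ be the position of $u$ in this
order. We set
\[r=U^5\qquad\text{and}\qquad L=U^6\lceil n/z\rceil.\]

\subsection{The algorithm}
\paragraph{The network.}
Every arc $a$ of the network has a capacity $c(a)$ and a base length $w(a)\ge1$.
The arcs of $D[W]$ are called \emph{real} and have capacity $r$. For each
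$j\ge0$, divide $W$ into consecutive \emph{$j$-chunks} of $2^jz$ vertices, the
last of which may be shorter. The base length of a real arc is $2^j$ for the
least $j$ such that its ends lie in equal or adjacent $j$-chunks. Hence
\begin{equation}\label{eq:base}
w(u,v)\le1+2|\tau(u)-\tau(v)|/z.
\end{equation}
For every $i<h$ and every $i$-cluster $C$, we add a \emph{hub} $x_{i,C}$. Each
$u\in C$ with $\mu_i(u)>0$ is joined to the hub by an arc in each direction, of
capacity $\mu_i(u)$ and base length $\lceil|C|/z\rceil$.

An arc $a$ that has been used by $k$ paths has the \emph{price} and \emph{length}
\[p(a)=2^{\lfloor k/c(a)\rfloor-\lceil10\log n\rceil},\qquad
\len(a)=\max(w(a),p(a)).\]
Prices are stored only for arcs that have been used.

\paragraph{Finding paths.}
Every vertex, including the hubs, has an integer label $d(u)$, initially zero. An
arc $a=(u,v)$ is \emph{admissible} if $d(u)\ge d(v)+\len(a)$. We use a procedure,
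implemented below, that for a given $u$ either returns an admissible arc leaving
$u$, or certifies that $d(u)<d(v)+2\len(a)$ for every arc $a=(u,v)$.

As long as some source has unused amount and a label below $L$, we grow a path
from it. Let $u$ be the last vertex of the path.
\begin{itemize}
\item If $u$ is a sink with unused amount, we \emph{accept} the path. We output
its two ends as a pair, add its real arcs to $F$, update the prices, and start
anew.
\item Otherwise we call the procedure for $u$. If it returns an arc, we append
that arc. If not, we increase $d(u)$ by one and remove $u$ from the path.
\end{itemize}

Labels decrease along the path, so the path is simple, its length is less than
$L$, and no label ever exceeds $L$. Since labels and lengths only grow, the
algorithm maintains
\begin{equation}\label{eq:label}
d(u)\le d(v)+2\len(a)\qquad\text{for every arc }a=(u,v).
\end{equation}
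At the end, the sources with unused amount have label $L$, and the sinks with
unused amount have label zero.

\begin{lemma}\label{lem:load}
Every arc $a$ is used by $O(c(a)\log n)$ accepted paths. After $P$ accepted
paths, $\Phi=\sum_ac(a)p(a)$ is at most $1+PL$.
\end{lemma}
\begin{proof}
An arc is used only while its price is less than $L$, which gives the first
claim. Initially $\Phi\le1$. When the price of $a$ doubles from $p$ to $2p$, the
sum $\Phi$ grows by $c(a)p$, which is the total price paid in the last $c(a)$ uses
of $a$. Each path pays less than $L$.
\end{proof}

This proves the third item of Main Lemma~\ref{ml:route}. Consider calls on
disjoint sets $W$. Their paths put a load of $O(r\log n)$ on each real arc.
Replace each passage $u\to x_{i,C}\to v$ by one unit of demand from $u$ to $v$.
For a fixed $i$, these pairs lie inside parts of $\PP_i$, and each vertex $u$
sends and receives $O(\mu_i(u)\log n)$. By (H2), the demands of all $i$ together
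are routable in $H$ with congestion $O(hU^4\log n)\le r$.

\subsection{Implementation}
For each $j$ with $2^j\le L$, and each ordered pair $(X,Y)$ of equal or adjacent
$j$-chunks, we keep a search structure with parameter $Q_1$. It holds the real
arcs from $X$ to $Y$ of price at most $2^j$, and gives the column $v$ the level
$\lfloor d(v)/2^j\rfloor$. Growing prices cause deletions and growing labels cause
raises. All arcs in the structure have length at most $2^j$. Conversely, every
real arc of length $2^j\le L$ is in one of the structures for $j$.

For a vertex $u\in W$, the procedure calls $\Lowest(u)$ in the $O(\log n)$
structures with $u\in X$. Suppose that a structure for $j$ returns a column $v$ of
level $\ell$. If $d(u)\ge(\ell+2)2^j$, then $d(u)>d(v)+2^j$, and so $(u,v)$ is
admissible. Otherwise $d(u)<d(v')+2\cdot2^j$ for every arc $(u,v')$ of that
structure. Lengths of real arcs are powers of two, and arcs longer than $L$ need
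no certificate, so this deals with all real arcs. The arcs to and from hubs are
only $O(hn)$ in number, and are handled directly. For this, each hub keeps its
outgoing arcs $a=(x,v)$ in a heap ordered by $d(v)+\len(a)$.

\begin{lemma}
The algorithm takes $\tO(n^2/U^4)$ time.
\end{lemma}
\begin{proof}
There are $\tO(nL)$ label increases, and the accepted paths have at most
$PL\le nU^6L$ arcs in total. So the structures receive $\tO(U^{12}n^2/z)$
operations. Even after multiplying by $Q_1^4$, this is $O(n^2/U^4)$. It remains to
bound, for each $j$, the other terms of Main Lemma~\ref{ml:search}. Let $N=2^jz$.
The structures for $j$ have height $O(U^6n/N)$.

If $N\le n/U^4$, we use separate $N\times N$ structures, padded with zeros. There
are $O(n/N)$ of them, and including their reading costs they take
\[\tO\Bigl(\frac nN\Bigl(N^2+\frac{U^6n}N\cdot\frac{N^2}{Q_1}\Bigr)\Bigr)
=\tO(n^2/U^4)\]
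time.

If $N>n/U^4$, we use shared structures. The matrix is that of $D$ without the arcs
of price above $2^j$, the columns outside $Y$ have level $\infty$, and only rows
in $X$ are queried. By Lemma~\ref{lem:load}, at most $(1+PL)/2^j=n^{1+o(1)}$ arcs
have such a price, so the matrix differs from $A$ in at most $n^{1.7}$ entries.
There are $O(U^4)$ structures, each of height $O(U^{10})$, and they take
$\tO(U^{14}n^2/Q_1)$ time.
\end{proof}

\subsection{Finding the cut}
With the final labels, define $\pi(u)=d(u)+4\tau(u)/z$ for $u\in W$. Choose
$\theta$ uniformly from $[L/2,L)$, and let $Z=\{u\in W:\pi(u)>\theta\}$. Since
$4n/z\le L/2$, the set $Z$ satisfies the first item of Main Lemma~\ref{ml:route}.

\begin{lemma}\label{lem:cut}
With probability at least $1/2$, there are $O((P+\nu(W))/r+z^2)$ real arcs leaving
$Z$.
\end{lemma}
\begin{proof}
For a real arc $a=(u,v)$, let $\gap(a)=\pi(u)-\pi(v)$. The arc can leave $Z$ only
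if its gap is positive, and then does so with probability at most $2\gap(a)/L$.
When it does, both $\pi(u)$ and $\pi(v)$ are within $\gap(a)$ of $\theta$.

By \eqref{eq:base} and \eqref{eq:label}, an arc that is not backward has
$\gap(a)\le2+2p(a)$. A backward arc that (H1) assigns to a cluster $C$ has
$\gap(a)\le2+2p(a)+8|C|/z$. So every real arc falls into one of three cases.

\paragraph{Case 1: $\gap(a)\le6p(a)$.}
Real arcs have capacity $r$, so the expected number of these arcs that leave $Z$
is at most $12\Phi/(rL)=O((P+1)/r)$.

\paragraph{Case 2: $\gap(a)\le6$.}
The expected number of vertices $u$ with $|\pi(u)-\theta|\le6$ is at most
$24n/L=o(z)$. With probability $1-o(1)$ there are at most $z$ of them, and then at
most $z^2$ arcs of this case leave $Z$.

\paragraph{Case 3: $a$ is backward and $6<\gap(a)\le24|C|/z$.}
Let $i$ be the index assigned to $a=(u,v)$. The arc leaves $Z$ with probability
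at most $48|C|/(zL)$. If $i=h$, this is at most $1/r$, so these arcs contribute at
most $\nu(W)/r$ in expectation. Now let $i<h$. Then $\mu_i(u)>0$, and $u$ is joined
to the hub $x=x_{i,C}$ by two arcs.

Suppose that one of these two arcs, say $a'$, has $p(a')>r|C|/z$. At most
$\mu_i(u)=c(a')$ arcs with tail $u$ have the index $i$, and each of those in this
case leaves $Z$ with probability at most $48p(a')/(rL)$. Summed over all $u$ and
$i$, the expectation is at most $48\Phi/(rL)=O((P+1)/r)$.

Suppose instead that both prices are at most $r|C|/z$. In this case $|C|>z/4$, so
both lengths are also at most $r|C|/z$, and \eqref{eq:label} gives
$|d(u)-d(x)|\le2r|C|/z$. Put $\pi(x)=d(x)+4\min_{y\in C}\tau(y)/z$. If $a$ leaves
$Z$, then
\[|\theta-\pi(x)|\le(24+4+2r)|C|/z\le3r|C|/z.\]
For each $i$ the sizes of the $i$-clusters sum to at most $n$. Hence the
probability that $\theta$ is this close to $\pi(x)$ for even one hub $x$ is at
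most $12hrn/(zL)\le12h/U=o(1)$.

\medskip
The lemma follows by applying Markov's inequality to the sum of the expectations.
\end{proof}

We try $O(\log n)$ values of $\theta$, estimate each cut within a factor of two by
Lemma~\ref{lem:count}, and return the one with the least estimate. This proves the
second item and completes the proof of Main Lemma~\ref{ml:route}.

\section{Adding a level to the hierarchy}\label{sec:level}
In this section we prove Main Lemma~\ref{ml:level}. We write $\bar\nu=\nu(V)$ and
$\eta=\max(1,\lfloor\bar\nu/n\rfloor)$. We place $2\lceil\nu(u)/\eta\rceil$
\emph{tokens} on each vertex $u$, and think of each token as having weight $\eta$.
There are $O(n)$ tokens, and their total weight is at most $4\bar\nu$.

We are in the \emph{dense case} if $\bar\nu\ge nU^3$. In this case, let $H_0$ contain
each arc of $D$ independently with probability $1/U^2$. It can be generated in
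$\tO(n^2/U^2)$ time by skipping directly from one sampled cell to the next. There
are at most $n^n$ ordered partitions of $V$, so a Chernoff bound and a union bound
show that, with high probability,
\begin{equation}\label{eq:sample}
\begin{gathered}
\text{every ordered partition with $y$ backward arcs in $H_0$}\\
\text{has $O(U^2(y+n\log n))$ backward arcs in $D$.}
\end{gathered}
\end{equation}

\subsection{Matching the tokens}
Let $W\subseteq V$ hold $T$ tokens, divided into halves $X$ and $Y$. A
\emph{matching step from $X$ to $Y$} computes a non-negative $X\times Y$ matrix
$\Pi$, with row and column sums at most one, and a set $Z\subseteq W$. Every token
of $X$ with row sum below one lies in $Z$, and every token of $Y$ with column sum
below one lies outside $Z$.

We first match tokens of $X$ and $Y$ that lie on the same vertex, as long as this
is possible. The remaining tokens act as sources and sinks, on disjoint sets of
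vertices. There are two ways to continue.
\begin{itemize}
\item In the dense case we use $H_0[W]$, and otherwise, if $|W|\le n/U^2$, we use
$D[W]$. We give each arc of this graph capacity $U^3$ and each token the amount
$\eta$, and compute a maximum flow by Lemma~\ref{lem:mcf}. Its path decomposition,
divided by $\eta$, gives $\Pi$. Let $Z$ be the set of vertices of $W$ reachable in
the residual graph from sources with unused amount. The arcs leaving $Z$ are
saturated and those entering it are unused, so at most $\eta T/U^3$ arcs of this
graph leave $Z$. We add the arcs of the flow to $H$.
\item In the remaining case we apply Main Lemma~\ref{ml:route} to the given
hierarchy, with the amount $U^2\eta$ for each token. The total is at most
$4U^2\bar\nu\le nU^6$. The multiplicities of the returned pairs, divided by
$U^2\eta$, give $\Pi$. Since $\nu(W)\le\eta T$, there are $O(\eta T/U^3+z^2)$ arcs
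of $D[W]$ leaving $Z$. We add $F$ to $H$.
\end{itemize}
The flow of a vertex is distributed greedily among its tokens. Matching steps on
pairwise disjoint sets $W$ take $\tO(n^2/U^2)$ time in total, since at most $U^2$ of
them are of the second kind. Their demands $\eta\Pi$ are together routable in the
enlarged $H$ with congestion $O(U^3\log n)$.

\subsection{The cut-matching game}
Let $J=\Theta(\log^2n)$ with a large constant, and let $\beta=1/(128J)$. On a set $W$
with $T>0$ tokens we play the following game for $J$ rounds. We maintain, as an
implicit product, a doubly stochastic $T\times T$ matrix $K$, which is initially
the identity.

In round $j$, choose a uniformly random $g\in\{-1,1\}^T$, and split the tokens into
halves $X$ and $Y$ at a median of the vector $Kg$. Do a matching step in each
direction. If in one of them the entries of $\Pi$ sum to at most $T/2-\beta T$, the
game \emph{stops} and returns the set $Z$ of that step. In this case both $Z$ and
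$W\setminus Z$ hold at least $\beta T$ tokens.

Otherwise, let $\Pi_j$ be the $T\times T$ matrix formed by the two steps. Greedily
increase entries in $X\times Y$ and $Y\times X$ to obtain a doubly stochastic
matrix $\widehat\Pi_j$. The total increase is at most $2\beta T$. Then replace $K$
by $\frac12(I+\widehat\Pi_j)K$.

All numbers have $\log^{O(1)}n$ bits, and a product of $K$ with a vector is computed
one factor at a time. Up to logarithmic factors, the running time is therefore
that of the matching steps.

\begin{lemma}\label{lem:game}
If the game does not stop, we can mark all but $T/16$ tokens as \emph{good} so that
the following holds. Every demand between good tokens, in which each token sends
and receives at most one, can be routed along the pairs of $\Pi_1,\dots,\Pi_J$,
using at most $3\Pi_j[a,b]$ on the pair $(a,b)$ of round $j$.
\end{lemma}
\begin{proof}
We first repeat the argument of~\cite{KRV,Lou}.

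\begin{claim}
With high probability, all entries of the final $K$ are at most $1.1/T$.
\end{claim}
\begin{proof}
Let $K_a$ be the row of a token $a$, and let $\Psi=\sum_a\|K_a-\mathbf 1/T\|^2$. By
convexity, round $j$ decreases $\Psi$ by at least
$\frac14\sum_{a,b}\widehat\Pi_j[a,b]\,\|K_a-K_b\|^2$. Let $x=Kg$, and let $\bar x$ be
the mean of its entries. By Hoeffding's inequality,
$(x_a-x_b)^2=O(\log n)\|K_a-K_b\|^2$ for all $a,b$ with high probability. Since
$\widehat\Pi_j$ only joins tokens on opposite sides of a median,
\[\sum_{a,b}\widehat\Pi_j[a,b](x_a-x_b)^2\ge\sum_a(x_a-\bar x)^2.\]
The right side has expectation $\Psi$ and is at most $T\Psi$. So each round
multiplies the expectation of $\Psi$ by $1-\Omega(1/\log n)$, where we set $\Psi=0$
if the game stops. After $J$ rounds, $\Psi\le1/(100T^2)$ with high probability.
\end{proof}

Let $K'=\frac12(I+\Pi_J)\cdots\frac12(I+\Pi_1)$, so that $0\le K'\le K$ entrywise.
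Replacing the factors of $K$ by those of $K'$ one at a time loses at most $\beta T$
from the sum of the entries in each step. Call a token good if its row sum and its
column sum in $K'$ are both at least $3/4$. These sums are found with two
matrix-vector products, and at most $8J\beta T=T/16$ tokens are not good.

For good tokens $a$ and $b$, the claim gives
\[\sum_y\min(K'[a,y],K'[y,b])\ge\sum_y\bigl(K'[a,y]+K'[y,b]-1.1/T\bigr)\ge0.4.\]
We send the demand from $a$ to $b$ through intermediate tokens $y$, in proportion
to these minima. The first legs form a demand that is entrywise at most $2.5K'$,
and so do the second legs. Finally, the demand $K'$ can be routed by following the
factors of the product. All factors have row and column sums at most one, so this
uses at most $\Pi_j[a,b]/2$ on each pair of round $j$.
\end{proof}

\subsection{Putting things together}
\begin{proof}[Proof of Main Lemma~\ref{ml:level}]
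We start from the ordered partition with the single part $V$, and play the game on
every part $W$ that holds tokens. If the game stops, we replace $W$ by
$W\setminus Z$ followed by $Z$, and recurse on both. The new backward arcs are
exactly the arcs from $Z$ to $W\setminus Z$. Each split reduces the number of
tokens by a factor of $1-\beta$, so the recursion has depth $O(\log^3n)$. The sets
at one depth are disjoint, and hence the total time is $\tO(n^2/U^2)$. This also
bounds the number of arcs added to $H$. Let $\PP_h$ be the final partition.

We claim that $\PP_h$ has $o(\bar\nu)$ backward arcs in $D$. In the dense case it has
$\tO(\bar\nu/U^3)$ backward arcs in $H_0$, and so $\tO(\bar\nu/U+nU^2)=o(\bar\nu)$ in $D$
by~\eqref{eq:sample}. Otherwise it has $\tO(\bar\nu/U^3+U^2z^2)$ backward arcs in $D$,
which is $o(\bar\nu)$ because $\bar\nu>U^3z^2$.

Let $b(u)$ be the estimates of Lemma~\ref{lem:count} for $\PP_h$, and let $g(u)$ be
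the number of good tokens on $u$. We keep $\mu_0,\dots,\mu_{h-1}$, and define the
last two weights of the new hierarchy by
\[\mu_h(u)=\min(\nu(u),\eta g(u)),\qquad
\mu_{h+1}(u)=\nu(u)-\mu_h(u)+b(u).\]
The tokens that are not good have total weight at most $4\bar\nu/16$. Therefore
$\mu_{h+1}(V)\le\bar\nu/4+o(\bar\nu)\le\bar\nu/2$.

For (H1), consider an arc that is backward in the new induced order. If it is
backward in $\PP_h$, we give it the index $h+1$. Otherwise its ends lie in one part
of $\PP_h$ and it was backward in the old order, with some index $i$. Its ends
then lie in one new $i$-cluster. If $i<h$, it keeps its index. Of the at most
$\nu(u)$ such arcs with tail $u$ and $i=h$, up to $\mu_h(u)$ keep their index and
the others get $h+1$. This respects all the weights.

Condition (H2) still holds for $i<h$, because $H$ has only grown. For $i=h$, spread
the demand of each vertex evenly over its good tokens, so that each token sends
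and receives at most $\eta$. By Lemma~\ref{lem:game}, it suffices to route the
demands $3\eta\Pi_j$ for all rounds $j$ and all parts of $\PP_h$. The parts are
disjoint, so this can be done in $H$ with congestion $O(JU^3\log n)\le U^4$.
\end{proof}

\end{document}
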